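\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title[Asymptotic completeness]{Asymptotic completeness for a particle interacting with a Bose-Einstein condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a classical tracer particle coupled to the sound field of a Bose-Einstein condensate in three dimensions. We prove that every solution of finite energy resolves, in the energy norm, into a subsonic or sonic traveling wave and a free wave. The coupling, the initial field and the initial velocity may be arbitrarily large. The result covers every Schwartz potential whose Fourier transform has no zeros, and every nonzero smooth, spherically symmetric potential of finite range.
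\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of a heavy particle in a dense, weakly interacting Bose gas at zero temperature. We use the mean-field model analyzed by Egli, Fr\"ohlich, Gang, Shao and Sigal \cite{EFGSS}. In units in which the mass of the particle and the speed of sound equal $1$, it reads
\begin{align}\label{eq.model}
\dot X_t&=v_t,\qquad \dot v_t=\int_{\R^3}\nabla W(\cdot-X_t)\,\Re\beta_t,\\
\notag i\dot\beta_t&=-\Delta\beta_t+\Re\beta_t+W(\cdot-X_t).
\end{align}
The real potential $W$ couples the position $X_t\in\R^3$ to the excitation field $\beta_t$. The energy space $\mc E$ of the field has the norm
\[ \|\beta\|_{\mc E}^2=\|\nabla\beta\|_{L^2}^2+\|\Re\beta\|_{L^2}^2 . \]
A \emph{free wave} is a solution of $i\dot\beta_t=-\Delta\beta_t+\Re\beta_t$.

For every $|p|\le1$, the system has a traveling wave $X_t=pt$, $\beta_t=\gamma_p(\cdot-pt)$. The main theorem of \cite{EFGSS} says that the waves with $|p|<1$ are asymptotically stable under small, spatially localized perturbations, provided $W$ is spherically symmetric and $\hat W$ has no zeros. We show that traveling waves and free waves describe the asymptotics of \emph{all} solutions. The following is a special case of the results stated in Section \ref{sec.results}.

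\begin{thm}[Asymptotic completeness]\label{thm.intro}
Let $W$ be a real Schwartz function. Suppose that either $\hat W$ has no zeros, or $W$ is nonzero, spherically symmetric and compactly supported. Then for all $X_0,v_0\in\R^3$ and $\beta_0\in\mc E$ there are a velocity $v_\infty$ with $|v_\infty|\le1$ and a free wave $\beta^+_t\in\mc E$ such that, as $t\to\infty$,
\begin{equation}\label{eq.main}
\dot v_t\to0,\qquad v_t\to v_\infty,\qquad \|\beta_t-\gamma_{v_\infty}(\cdot-X_t)-\beta_t^+\|_{\mc E}\to0 .
\end{equation}
\end{thm}

In particular, Cherenkov friction brings every supersonic particle down to the speed of sound or below. When $\hat W$ has no zeros, the data are localized and $|v_\infty|<1$, we also obtain the convergence rates of \cite{EFGSS} without smallness or symmetry. Some hypothesis on $\hat W$ is needed, since there are Schwartz potentials for which the particle moves on a circle forever.

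The earlier results on \eqref{eq.model} that we know of are perturbative. Besides \cite{EFGSS}, there are two papers of Fr\"ohlich and Gang on weak coupling and small initial fields. The first \cite{FG1} treats subsonic initial velocities. The second \cite{FG2} proves deceleration to the speed of sound when $1.1\le|v_0|\le10$ and $W=(-\Delta)^nV$ with $n\ge3/4$. L\'eger \cite{Le} allows any initial velocity, but works in five dimensions, with weak coupling, small fields and $\hat W(0)=0$. These four papers admit some potentials that are not covered here.

For a relativistic particle coupled to the \emph{wave equation}, Komech and Spohn \cite{KS}, building on \cite{KSK}, proved convergence of all finite-energy solutions to traveling waves in local norms. Scattering in the energy norm at weak coupling is shown in \cite{IKS}. For a Schr\"odinger field, Komech and Kopylova \cite{KK} treat data near a traveling wave. We take from \cite{KS} the plan of first showing $\dot v_t\to0$ and then using conservation of energy and momentum. The proof of $\dot v_t\to0$ in \cite{KSK,KS} relies on the strong Huygens principle and on the particle being slower than the waves, and both fail for \eqref{eq.model}. We replace them by two new results: a trajectory that emits no high-frequency radiation is a straight line (Theorem \ref{thm.rigid}), and a particle of finite energy gains only a sublinear distance on a sound signal (Proposition \ref{prop.speed}).

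\subsection{Notations}

We write $\jb x=(1+|x|^2)^{1/2}$, use the unitary Fourier transform, and denote the Schwartz class by $\mc S$. The relation $f\ls g$ means $f\le Cg$, and $f\simeq g$ means $f\ls g\ls f$. We set
\[ h(\xi)=|\xi|\jb\xi,\qquad h_p(\xi)=h(\xi)-p\cdot\xi,\qquad u(\xi)=|\xi|/\jb\xi, \]
and, for $f\in L^1(\R^3)$,
\[ \phi_f(t,x)=\int_{\R^3}e^{i(th(\xi)-\xi\cdot x)}f(\xi)\,d\xi . \]
The decay estimates for $\phi_f$ that we use are collected in Appendix \ref{sec.decay}. Finally, $\mc K$ is the Hilbert space $L^2(\R^3,|\xi|^2d\xi)$.

\section{Basic properties of the equations of motion}

Throughout, $W\in\mc S$ is real. By \cite[Theorem 2.2]{EFGSS}, any data in $\R^6\times\mc E$ give a unique global solution of \eqref{eq.model}, continuous in that space.

\subsection{A Change of Variables}

As in \cite{GNT,EFGSS}, put $\hat B=u^{-1}\widehat{\Re\beta}+i\,\widehat{\Im\beta}$. The map $\beta\mapsto\hat B$ is a real-linear isometry of $\mc E$ onto $\mc K$, and it turns the free evolution into multiplication by $e^{-ith}$. The field in the frame of the particle, $b_t=e^{i\xi\cdot X_t}\hat B_t$, satisfies
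\begin{equation}\label{eq.b}
i\dot b_t=h_{v_t}b_t+\hat W,\qquad \dot v_t=\int\xi u\,\Im\big(\overline{\hat W}b_t\big)\,d\xi .
\end{equation}
With $\Theta_t=e^{-i(th-\xi\cdot X_t)}$, the first equation integrates to
\begin{equation}\label{eq.duhamel}
b_t=\Theta_t(\hat B_0-iI_t),\qquad I_t=\int_0^t\Theta_s^{-1}\hat W\,ds .
\end{equation}
The profile $\gamma_p$ corresponds to $g_p=-\hat W/h_p$. It belongs to $\mc K$ for all $|p|\le1$, because $\int_{\mathbb S^2}(\jb\rho-p\cdot\theta)^{-2}d\theta\ls\rho^{-2}$.

\subsection{Conserved Quantities}

From \eqref{eq.b} we get $\partial_t|b_t|^2=-2\Im(\overline{\hat W}b_t)$. It follows that the energy and the momentum,
\[ \frac12|v_t|^2+\frac12\|b_t\|_{\mc K}^2+\Re\int u\overline{\hat W}b_t\,d\xi,\qquad v_t+\frac12\int\xi u|b_t|^2d\xi, \]
are constant. Hence $v_t$ and $\|b_t\|_{\mc K}$ are bounded, and by \eqref{eq.b} so are $\dot v_t$ and $\ddot v_t$. A linear combination of the two conserved quantities shows that, for each $|p|\le1$,
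\begin{equation}\label{eq.Lambda}
\Lambda_p=|v_t-p|^2+\int uh_p\,|b_t-g_p|^2d\xi
\end{equation}
is independent of $t$. Note that $0\le uh_p\le2|\xi|^2$.

\subsection{The Emitted Radiation}

\begin{lemma}\label{lem.rad}
As $t\to\infty$, $I_t$ converges weakly in $\mc K$ to some $I_\infty$. If $f\in C_c^\infty(\R^3\setminus\{0\})$ satisfies $|f|\ls|\hat W|$, then for all $t\ge0$,
\begin{equation}\label{eq.rad}
\int_{-t}^\infty\phi_f(s,X_{t+s}-X_t)\,ds=\phi_{I_\infty f/\hat W}(-t,-X_t),
\end{equation}
where $f/\hat W$ is taken to be $0$ at the zeros of $\hat W$.
\end{lemma}

\begin{proof}
By \eqref{eq.duhamel}, $I_t$ is bounded in $\mc K$. For $\psi\in C_c^\infty(\R^3\setminus\{0\})$ we have $\int I_t\psi\,d\xi=\int_0^t\phi_{\hat W\psi}(s,X_s)\,ds$, which converges by \eqref{eq.schwartz}. This proves the weak convergence. To get \eqref{eq.rad}, integrate $I_T$ against $\Theta_tf/\hat W$ and let $T\to\infty$.
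\end{proof}

\section{The Main Results}\label{sec.results}

\subsection{Asymptotic Completeness}

Call an entire function $w$ \emph{admissible} if
\[ w(q)=\prod_j\Big(1-\frac q{q_j}\Big),\qquad q_j>0,\qquad\sum_jq_j^{-2/3}<\infty . \]
The product may be finite or empty. Our hypotheses on the potential are the following.
\begin{itemize}
\item[(W1)] There is an integer $m\ge0$ such that $|\hat W(\xi)|\simeq|\xi|^m$ for small $|\xi|$.
\item[(W2)] There are an admissible $w$ and $R>0$ such that $|w(|\xi|^2)|\le C_E|\hat W(\xi)|$ on each compact set $E\subset\{|\xi|>R\}$.
\end{itemize}

\begin{thm}\label{thm.main}
Assume \textup{(W1)} and \textup{(W2)}. For every solution of \eqref{eq.model} with $\beta_0\in\mc E$, there are $v_\infty$ with $|v_\infty|\le1$ and a free wave $\beta_t^+\in\mc E$ for which \eqref{eq.main} holds.
\end{thm}

This implies Theorem \ref{thm.intro}. If $\hat W$ has no zeros, take $m=0$ and $w=1$. If $W\ne0$ is radial and compactly supported, then $\hat W$ is an entire function of $|\xi|$ of exponential type. So (W1) holds, and by Jensen's formula the positive zeros $\kappa_j$ of this function, listed with multiplicity, satisfy $\kappa_j\gtrsim j$. Thus (W2) holds with $q_j=\kappa_j^2$.

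Theorem \ref{thm.main} is proved in Section \ref{sec.mainpf}. It rests on the next result, proved in Section \ref{sec.rigidpf}, in which no equation of motion is imposed on the trajectory.

\begin{thm}\label{thm.rigid}
Let $Y\in C^2(\R;\R^3)$ have bounded velocity, let $w$ be admissible, and let $R>0$. Suppose that
\[ \mc F_Y(f):=\int_\R\phi_f(s,Y_s)\,ds \]
vanishes whenever $f=w(|\xi|^2)\psi$ with $\psi\in C_c^\infty(\{|\xi|>R\})$. Then $\ddot Y\equiv0$.
\end{thm}

\subsection{Rates of Convergence and a Counterexample}

\begin{thm}\label{thm.rates}
Suppose that $\hat W$ has no zeros. Assume that $\beta_0\in\mc S$, or that $|v_0|<1$ and $\beta_0-\gamma_{v_0}(\cdot-X_0)\in\mc S$. If $|v_\infty|<1$, then there is $\bar X\in\R^3$ such that
\[ |\dot v_t|\ls\jb t^{-4},\qquad|v_t-v_\infty|\ls\jb t^{-3},\qquad|X_t-v_\infty t-\bar X|\ls\jb t^{-2}. \]
Moreover, the real and imaginary parts of $\beta_t-\gamma_{v_\infty}(\cdot-\bar X-v_\infty t)$ have $L^\infty$-norms $O(\jb t^{-3/2})$ and $O(\jb t^{-4/3})$, respectively.
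\end{thm}

\begin{remark}
If $|v_0|\le1$, then \eqref{eq.Lambda} gives $|v_\infty-v_0|\le\sqrt2\,\|\beta_0-\gamma_{v_0}(\cdot-X_0)\|_{\mc E}$, which yields an explicit sufficient condition for $|v_\infty|<1$. The rate $t^{-4/3}$ improves the rate $t^{-1+\varepsilon}$ of \cite{EFGSS}. We prove no rate when $|v_\infty|=1$.
\end{remark}

\begin{proposition}\label{prop.circle}
There is a radial $W\in\mc S$ with $\hat W(0)\ne0$ for which \eqref{eq.model} has a finite-energy solution with $X_t=r(\cos t,\sin t,0)$, $r>0$. Hence \textup{(W2)} cannot be dropped from Theorem \ref{thm.main}.
\end{proposition}

These two statements are proved in Section \ref{sec.ratespf}.

\section{Proof of Theorem \ref{thm.rigid}}\label{sec.rigidpf}

\subsection{Setup and Outline}

Suppose that $Y$ is not affine. We construct waves which, along the trajectory, concentrate at a single time and do not oscillate there. Laplace's method then shows that their integrals are not zero. We start from solutions of the Schr\"odinger equation whose leading part is the $n$-th power of a holomorphic function of time and of $x_1+ix_2$. We then filter out the low frequencies, and finally pass from the dispersion law $|\xi|^2$ to $h$. The use of complex null frequencies is borrowed from inverse problems \cite{SU}. The construction of the peak is in the spirit of Wermer's maximality theorem \cite{We}.

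The hypothesis is invariant under space-time translations and rotations. So we may assume $Y_0=0$ and $\dot Y_0\ne0$. Let $L=1+\sup|\dot Y|$. The function $(Y_s-s\dot Y_0)/s^2$ is real, continuous, $O(\jb s^{-1})$ and not identically zero. Its Cauchy transform therefore does not vanish identically in the lower half-plane, and there is $y>0$ with
\[ V:=\int_\R\frac{Y_s-s\dot Y_0}{s^2(s+iy)}\,ds\ne0 . \]
Write $z=x_1+ix_2$, and let $z_s$ be the value of $z$ at $x=Y_s$. Each of the conditions $V_1+iV_2\ne0$ and $\dot z_0\ne0$ excludes a proper analytic subset of $SO(3)$, so after a rotation both hold. We put
\[ \zeta=\zeta(\tau)=\frac1{\tau+iy}. \]
The closure $\mc C$ of $\zeta(\R)$ is a circle. In this section, constants are independent of $n$, and $n$ is large.

\subsection{A Peak Function}

\begin{lemma}\label{lem.peak}
There are $\nu\in\C$ with $\nu\dot z_0\notin\R$, a polynomial $Q$ without zeros on $\mc C$, and $c>0$, such that $\sigma(\tau,z)=Q(\zeta)e^{\nu\zeta z}$ and $\sigma_*(s)=\sigma(s,z_s)$ satisfy
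\begin{equation}\label{eq.peak}
\sigma_*(0)=1,\qquad\sigma_*'(0)=0,\qquad|\sigma_*(s)|\le\exp\Big(-\frac{cs^2}{s^2+y^2}\Big)\quad(s\in\R).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\nu$ with $\Re(\nu(V_1+iV_2))<0$ and $\nu\dot z_0\notin\R$. Define $a$ by
\[ \Re\big[\nu\zeta(s)(z_s-s\dot z_0)\big]=\frac{s^2}{s^2+y^2}\,a(s). \]
Then $a$ is bounded and continuous, and $\int a(s)(s^2+y^2)^{-1}ds<0$.

The function $\Xi=2iy\zeta-1$ maps the upper half-plane onto the unit disc, with $\Xi(0)=1$ and $\Xi'(0)=2i/y$. It carries $(s^2+y^2)^{-1}ds$ to a multiple of arc length. As a function on the unit circle, $a$ is bounded, continuous except at one point, and of negative mean. Hence there is a real trigonometric polynomial $\tilde a$ of negative mean with $\tilde a\ge a+c$ for some $c>0$. Since $s^2/(s^2+y^2)=|1-\Xi|^2/4$, there is a polynomial $P$ in $\Xi$ such that, as a function of $s$,
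\[ \Re P(s)=-\frac{s^2}{s^2+y^2}\,\tilde a(s),\qquad P(0)=0 . \]
Clearly $\Re P'(0)=0$. The Poisson formula and the Cauchy--Riemann equations give
\[ -\Im P'(0)=\frac1\pi\int_\R\frac{\Re P(s)}{s^2}\,ds>0 . \]
After multiplying $\nu$, $P$ and $c$ by the same positive number, we have $P'(0)=-2i/y$. Then
\[ \Xi(s)\exp\big(P(s)+\nu\zeta(s)(z_s-s\dot z_0)\big) \]
has the three properties in \eqref{eq.peak}. Because $s\zeta=1-iy\zeta$, this function equals $E(\zeta)e^{\nu\zeta z_s}$, where $E$ is entire and has no zeros on $\mc C$.

Let $Q$ be a Taylor polynomial of $E$ at $\zeta(0)$. Given $\varepsilon>0$, if the degree is large then $|Q/E-1|\le\varepsilon|\zeta-\zeta(0)|^2$ on $\mc C$. Since $|\zeta(s)-\zeta(0)|^2=y^{-2}s^2/(s^2+y^2)$, we obtain \eqref{eq.peak} with a smaller $c$.
\end{proof}

\subsection{Solutions of the Schr\"odinger Equation}

Define
\begin{align*}
f_n(\xi)&=e^{-y|\xi|^2+2n\nu(\xi_1+i\xi_2)}\,Q\Big(\frac{\xi_1-i\xi_2}{2in\nu}\Big)^n,\\
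\Phi_n(\tau,x)&=\int e^{i(\tau|\xi|^2-\xi\cdot x)}f_n(\xi)\,d\xi .
\end{align*}
Without the factor $Q^n$, this Gaussian integral equals $(\pi i\zeta)^{3/2}e^{-i\zeta|x|^2/4+n\nu\zeta z}$. The factor $Q^n$ acts on it as $Q(\partial_z/n\nu)^n$. Since $\partial_z\bar z=0$, we find
\begin{equation}\label{eq.Phi}
\Phi_n=\sigma^nA_n,\qquad A_n=(\pi i\zeta)^{3/2}e^{-i\zeta|x|^2/4}\bigg(\frac{Q(\zeta-\frac{i\zeta\bar z}{4n\nu})}{Q(\zeta)}\bigg)^n .
\end{equation}

We use this formula to extend $\Phi_n$ to
\[ \Omega=\{(\tau,x)\in\C\times\R^3:\ |\Im\tau|\le\eta\jb{\Re\tau},\ |x|\le2L\jb{\Re\tau}\}. \]
Fix $\eta>0$ so small that, within distance $2\eta$ of $\Omega$, the point $\zeta$ stays in a compact neighborhood of $\mc C$ free of zeros of $Q$, and $|\zeta|\simeq\jb{\Re\tau}^{-1}$. Then $\zeta x$ is bounded there. From \eqref{eq.Phi} we read off the following facts.
\begin{itemize}
\item Within distance $\eta$ of $\Omega$, the functions $\sigma$, $\partial_\tau\log\sigma$ and $\partial_\tau\log A_n$ are bounded.
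\item For real $\tau$ and $(\tau,x)\in\Omega$, we have $|A_n|\ls\jb\tau^{-3/2}$.
\item Near $(0,0)$, $A_n$ converges uniformly to a continuous $A$ with $A(0,0)\ne0$.
\end{itemize}
Moreover, the identity $\sigma_*'(0)=0$ says that
\begin{equation}\label{eq.q0}
\partial_\tau\log\sigma(0,0)=iq_*,\qquad q_*:=\nu\dot z_0/y\notin\R .
\end{equation}
Let $D=(inq_*)^{-1}\partial_\tau$, which corresponds to multiplying $f_n$ by $|\xi|^2/(nq_*)$. Put
\[ k=\big\lceil n/\sqrt{\log n}\,\big\rceil . \]
We will use repeatedly that $C^k=e^{o(n)}$, whereas $n^{-k/2}\le e^{-Cn}$ for every $C$ once $n$ is large.

\begin{lemma}\label{lem.D}
In $\Omega$ we have $|(D-1)^j\Phi_n|\le C^j(1+j/n)^j|\Phi_n|$ for all $j\ge0$. For each $\varepsilon>0$ there is a neighborhood of $(0,0)$, independent of $n$, in which $|(D-1)^j\Phi_n|\le\varepsilon^j|\Phi_n|$ for $j\le8k$ and large $n$.
\end{lemma}

\begin{proof}
Let $\Psi=e^{-inq_*\tau}\Phi_n$, so that $(D-1)^j\Phi_n=e^{inq_*\tau}D^j\Psi$. Suppose that $|\partial_\tau\log\Psi|\le n|q_*|\theta$ on the disc of radius $j/(n|q_*|\theta)$ about $\tau$. Cauchy's estimate then gives
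\[ |D^j\Psi(\tau)|\le j!\,(\theta/j)^je^j|\Psi(\tau)|\le(e\theta)^j|\Psi(\tau)| . \]
For the first claim, take $\theta=C(1+j/n)$, with $C$ so large that the radius is at most $\eta$. For the second, take $\theta=\varepsilon/e$, and use \eqref{eq.q0} and $k/n\to0$.
\end{proof}

\subsection{Filtering the Frequencies}

We now multiply $f_n$ by a function of $|\xi|^2$ that is divisible by $|\xi|^{2k}w(|\xi|^2)$ and yet hardly changes $\Phi_n$ near the peak.

Choose $r_1\le1/2$ so that $q_*\omega\notin\R$ whenever $|\omega-1|\le r_1$. Admissibility gives $|w(q)|\le e^{C|q|^{2/3}}$ on $\C$, and the same bound for $1/w$ on closed sectors that avoid the positive axis. Hence $G(\omega)=\omega^kw(nq_*\omega)$ satisfies $|G|^{\pm1}\le3^k$ for $|\omega-1|\le r_1$. Let $T$ be the Taylor polynomial of degree $k$ of $1/G$ at $1$. For $0\le l\le k$, define the entire functions
\[ p_l(\omega)=\omega^{-l}G(\omega)T(\omega)=\sum_{j\ge0}c_{l,j}(\omega-1)^j . \]
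On the disc $|\omega-1|\le r_2:=r_1/18$ we have
\begin{equation}\label{eq.p}
|p_0-1|\le9^k\sum_{j>k}18^{-j}\le2^{-k},\qquad|p_l|\le2^{l+1}.
\end{equation}

\begin{lemma}\label{lem.filter}
The series $\Phi_{n,l}=\sum_jc_{l,j}(D-1)^j\Phi_n$ converge locally uniformly in $\Omega$. There they satisfy $D\Phi_{n,l+1}=\Phi_{n,l}$ and $|\Phi_{n,l}|\le C^k|\Phi_n|$. In a fixed neighborhood of $(0,0)$,
\[ |\Phi_{n,l}|\ls2^l|\Phi_n|,\qquad|\Phi_{n,0}-\Phi_n|\ls2^{-k}|\Phi_n| . \]
\end{lemma}

\begin{proof}
On a circle $|\omega-1|=\varrho\ge1$ we have $|p_l|\le(C\varrho)^{2k}e^{C(n\varrho)^{2/3}}$. For $j>8k$, take $\varrho=j^{3/2}/n\ge n^{1/3}$. This gives $|c_{l,j}|\le C^j\varrho^{-3j/4}$, and $(1+j/n)\varrho^{-3/4}\le2n^{-1/4}$. By Lemma \ref{lem.D}, the terms with $j>8k$ therefore sum to at most $2^{-k}|\Phi_n|$.

For $j\le8k$, the estimates \eqref{eq.p} bound the Taylor coefficients of $p_l$ by $2^{l+1}r_2^{-j}$ and those of $p_0-1$ by $2^{-k}r_2^{-j}$. Now apply Lemma \ref{lem.D} with $\varepsilon=r_2/2$. The identity $D\Phi_{n,l+1}=\Phi_{n,l}$ follows from $\omega p_{l+1}=p_l$.
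\end{proof}

Our test function is
\[ F_n(\xi)=p_0\Big(\frac{\xi\cdot\xi}{nq_*}\Big)f_n(\xi). \]
Since $p_0$ has order less than $1$ and $f_n$ has Gaussian decay, dominated convergence gives, for real $\tau$,
\[ \Phi_{n,0}(\tau,x)=\int e^{i(\tau|\xi|^2-\xi\cdot x)}F_n(\xi)\,d\xi . \]
The function $F_n$ is entire. For $|\Im\xi|\le1$ it is bounded by $\exp(-y|\Re\xi|^2+Cn\jb{\Re\xi})$, so each of its Schwartz seminorms is at most $e^{Cn^2}$. On each bounded subset of $\C^3$ it is bounded by $n^{-k}e^{Cn}$.

Let $\chi\in C_c^\infty$ equal $1$ near $\{|\xi|\le R\}$. By \eqref{eq.schwartz}, $\mc F_Y$ is a tempered distribution. By hypothesis and a truncation at infinity, it annihilates $(1-\chi)F_n$. Therefore
\begin{equation}\label{eq.small}
|\mc F_Y(F_n)|=|\mc F_Y(\chi F_n)|\le e^{-n}.
\end{equation}

\subsection{Completion of the Proof of Theorem \ref{thm.rigid}}

We contradict \eqref{eq.small} by computing $\mc F_Y(F_n)$ directly. We use the Laplace transform \cite[\S29.3]{AS}
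\[ e^{-s\lambda}-e^{-s\sqrt{\lambda^2+1/4}}=\int_s^\infty e^{-\lambda\tau}\,\frac{sJ_1(\frac12\sqrt{\tau^2-s^2})}{2\sqrt{\tau^2-s^2}}\,d\tau,\qquad s\ge0,\quad\Re\lambda>0 . \]
Since $|J_1(r)|\ls r^{-1/2}$, we may let $\lambda\to-i(|\xi|^2+\frac12)$, and then $\sqrt{\lambda^2+1/4}\to-ih(\xi)$. Negative $s$ is handled by complex conjugation. With $\pm$ denoting the sign of $s$, we obtain
\begin{align}\label{eq.transmute}
\phi_{F_n}(s,x)&=e^{is/2}\Phi_{n,0}(s,x)-\int_s^{\pm\infty}\mc J(s,\tau)\Phi_{n,0}(\tau,x)\,d\tau,\\
\notag\mc J(s,\tau)&=e^{i\tau/2}\,\frac{sJ_1(\frac12\sqrt{\tau^2-s^2})}{2\sqrt{\tau^2-s^2}} .
\end{align}
We take $x=Y_s$. Then all the points $(\tau,x)$ in \eqref{eq.transmute} satisfy $|x|\le L|\tau|$.

\emph{The range $|s|\le\sqrt n$.} The kernel $\mc J$ is entire in $\tau$. From $|J_1(r)/r|\le e^{|\Im r|}/2$ and $|\Im\sqrt{\tau^2-s^2}|\le|\Im\tau|+|s|$ we get $|\mc J|\le e^{|s|+|\Im\tau|}$. Hence $|\partial_\tau^l\mc J|\le e^{l+|s|}$ for real $\tau$. Integrate by parts $k$ times in \eqref{eq.transmute}, using $\Phi_{n,l}=D\Phi_{n,l+1}$ and $|\Phi_{n,l}|\le e^{Cn}\jb\tau^{-3/2}$. The integral is then bounded by
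\[ e^{|s|}\Big[\sum_{l=1}^k(C/n)^l|\Phi_{n,l}(s,Y_s)|+(C/n)^ke^{Cn}\Big]. \]
By Lemma \ref{lem.filter} there is $s_0>0$ such that, uniformly for $|s|\le s_0$,
\[ \phi_{F_n}(s,Y_s)=\sigma_*(s)^n\big(e^{is/2}A(s,Y_s)+o(1)\big)+O(e^{-n}). \]
For $s_0\le|s|\le\sqrt n$, the same lemma and \eqref{eq.peak} give $|\phi_{F_n}(s,Y_s)|\le e^{-c'n}$ with $c'>0$.

\emph{The range $|s|\ge\sqrt n$.} For real $\tau$ with $|\tau|\ge|s|$, the disc of radius $\eta\sqrt n/2$ about $\tau$ stays in $\Omega$, and on it $|\Phi_{n,k}|\le e^{Cn}|\tau|^{-3/2}$. Since $\Phi_{n,0}=D^k\Phi_{n,k}$, Cauchy's estimate yields
\[ |\Phi_{n,0}(\tau,Y_s)|\le k!\,(Cn^{-3/2})^ke^{Cn}|\tau|^{-3/2}\le e^{-n}|\tau|^{-3/2}. \]
As $|\mc J|\ls|s|(\tau^2-s^2)^{-3/4}$, formula \eqref{eq.transmute} gives $|\phi_{F_n}(s,Y_s)|\ls e^{-n}/|s|$. We use this for $|s|\le e^{n^3}$. For larger $|s|$ we use the bound $e^{Cn^2}|s|^{-3/2}$ from \eqref{eq.schwartz}. The whole range contributes $O(n^3e^{-n})$.

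By \eqref{eq.peak}, $\log\sigma_*(s)=-\mu s^2+o(s^2)$ with $\Re\mu>0$. Rescaling $s$ by $\sqrt n$ and applying dominated convergence, we conclude that
\[ \sqrt n\,\mc F_Y(F_n)\longrightarrow A(0,0)\sqrt{\pi/\mu}\ne0 . \]
This contradicts \eqref{eq.small} and proves Theorem \ref{thm.rigid}. \qed

\section{Proof of Theorem \ref{thm.main}}\label{sec.mainpf}

\subsection{Setup and Outline}

Fix a solution, and let $L=1+\sup_t|v_t|$. We first deduce $\dot v_t\to0$ from Theorem \ref{thm.rigid}. We must then exclude a cloud of very long waves that follows a nearly sonic particle and is emitted and reabsorbed forever. For this we pair the waves emitted before time $t$ with those emitted after $t$, as in the double Duhamel argument of \cite{Ta}. This requires a kernel that decays faster than $t^{-2}$, while dispersion gives only $t^{-3/2}$. The same obstacle is the reason for working in five dimensions in \cite{Le}. The missing decay will come from a bound on how far the particle can run ahead of sound.

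\subsection{Relaxation of the Acceleration}

\begin{proposition}\label{prop.relax}
We have $\dot v_t\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $t_j\to\infty$. Since $v$, $\dot v$ and $\ddot v$ are bounded, a subsequence of $s\mapsto X_{t_j+s}-X_{t_j}$ converges in $C^2_{\mathrm{loc}}(\R)$ to some $Y$. Let $f$ be as in Theorem \ref{thm.rigid}, with $w$ and $R$ from (W2), and put $t=t_j$ in \eqref{eq.rad}. The left side tends to $\mc F_Y(f)$ by \eqref{eq.schwartz} and dominated convergence. The right side tends to $0$ by \eqref{eq.RL}. Hence $\ddot Y\equiv0$, and $\dot v_{t_j}\to0$ along the subsequence.
\end{proof}

\subsection{A Bound on Supersonic Motion}

\begin{proposition}\label{prop.speed}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for $0\le s\le t$,
\[ |X_t-X_s|\le(t-s)+C_\varepsilon\jb{t-s}^{1-\frac1{2+m}+\varepsilon}. \]
\end{proposition}

The proof uses a wave that detects a supersonic stretch of a trajectory, whatever the trajectory does before and after it. Fix $0<\delta<1/100$. In this section $k$ denotes a small frequency.

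\begin{lemma}\label{lem.test}
There is $c>0$ such that, for all small $k>0$, there is $f_k\in C_c^\infty$ supported in $k^{1+\delta}\le|\xi|\le k^{1-\delta}$, with $|f_k|\ls k^{-1/2}|\xi|^{-3/2}$, that has the following property. If $t\ge0$, if $Y:[-t,\infty)\to\R^3$ is $L$-Lipschitz with $Y_0=0$, and if
\begin{equation}\label{eq.super}
|Y_s|\ge(1+k^{2-4\delta})s-\frac1{2k}\qquad\text{for }0\le s\le k^{-3-\delta},
\end{equation}
then $\Re\int_{-t}^\infty\phi_{f_k}(s,Y_s)\,ds\ge c$.
\end{lemma}

\begin{proof}
Fix $\rho\in C_c^\infty((1,2))$ with $\rho\ge0$ and $\int\rho=1$. Put
\[ a(\kappa)=\frac{e^{-i\pi/4}}{\sqrt{k\kappa}}\int e^{-i\kappa r/k}\rho(r)\,dr,\qquad f(\xi)=\frac{i\,a(|\xi|)}{2\pi|\xi|}. \]
Then $\int_0^\infty\kappa^j|a|\,d\kappa\ls k^j$ for $j\ge0$, and
\begin{equation}\label{eq.radial}
\phi_f(s,x)=\int_0^\infty e^{is\kappa\jb\kappa}\,\frac{e^{i\kappa|x|}-e^{-i\kappa|x|}}{|x|}\,a(\kappa)\,d\kappa .
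\end{equation}
Below, $o(1)$ refers to $k\to0$ and is uniform in $t$ and $Y$.

\emph{Negligible frequencies and times.} For any $N$, the dyadic piece of $f$ at frequency $\lambda$ is $k^{-1/2}\lambda^{-3/2}\jb{\lambda/k}^{-N}$ times a bump, in the sense of Appendix \ref{sec.decay}. The pieces with $\lambda\ge1$ contribute $o(1)$ to $\phi_f$ in $L^1_sL^\infty_x$. By \eqref{eq.L1}, a piece with $\lambda\le1$ contributes at most
\begin{equation}\label{eq.piece}
C(\lambda/k)^{1/2}\jb{\lambda/k}^{-N}\log(2/\lambda).
\end{equation}
Let $f_k$ be the sum of the pieces supported in $k^{1+\delta}\le|\xi|\le k^{1-\delta}$. Then $\phi_f-\phi_{f_k}=o(1)$ in $L^1_sL^\infty_x$, so it suffices to prove the lower bound for $f$.

The times $|s|\ge k^{-3-\delta}$ contribute $o(1)$. Indeed, for $\lambda\le k^{1+\delta/4}$ we use \eqref{eq.piece}. For larger $\lambda$, estimate \eqref{eq.disp} lets us replace the logarithm in \eqref{eq.piece} by $(\lambda^3k^{-3-\delta})^{-1/2}\le k^{\delta/8}$. The times with $|s|\ge k^{-3/2}$ and $|Y_s|\le|s|/2$ also contribute $o(1)$, because \eqref{eq.inside} gives $|\phi_f|\ls k^{-1/2}|s|^{-3/2}$ there. We discard both sets of times.

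For the remaining times we compare \eqref{eq.radial} with
\[ \Gamma(s,r)=\Re\int_0^\infty e^{i(s\kappa^3/2+r\kappa)}a(\kappa)\,d\kappa . \]
This function has two positivity properties. First, by the Fresnel integrals,
\begin{equation}\label{eq.Gamma0}
\Gamma(0,r)=\sqrt\pi\int_{r'<kr}\frac{\rho(r')\,dr'}{\sqrt{kr-r'}},
\end{equation}
which is nonnegative and vanishes for $r\le1/k$. Second, $\Gamma(s,r)\ge0$ for all $s<0$ and $r\in\R$. This follows by scaling, and by averaging against $\rho$, from the identity \cite{Re}
\[ \int_0^\infty\cos\Big(\frac{\kappa^3}{12}+x\kappa+\frac\pi4\Big)\frac{d\kappa}{\sqrt\kappa}=2\pi^{3/2}\operatorname{Ai}(x)^2,\qquad x\in\R . \]

\emph{The range $|s|\le k^{-3+\delta}$.} Replace $\kappa\jb\kappa$ by $\kappa$ in \eqref{eq.radial}. The error is $O(|s|k^3\min(k,|Y_s|^{-1}))$, and its integral over the times not discarded is $O(k+k^\delta)$. The real part of \eqref{eq.radial} becomes
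\[ \frac{\Gamma(0,s+|Y_s|)-\Gamma(0,s-|Y_s|)}{|Y_s|}. \]
The second term vanishes, since $s-|Y_s|\le1/(2k)$. The first is nonnegative. By \eqref{eq.Gamma0}, its integral over $3/k\le s\le4/k$ is at least $(8L)^{-1/2}(4L)^{-1}$.

\emph{The range $k^{-3+\delta}\le|s|\le k^{-3-\delta}$.} Here $|Y_s|\ge|s|/2$. Replace $\kappa\jb\kappa$ by $\kappa+\kappa^3/2$. The error is $O(k^5)$, with integral $o(1)$. The real part of \eqref{eq.radial} becomes
\[ \frac{\Gamma(s,s+|Y_s|)-\Gamma(s,s-|Y_s|)}{|Y_s|}. \]
For $s<0$ the first term is nonnegative. In the three other cases, the argument $r=s\pm|Y_s|$ satisfies
\[ |r|\ge\tfrac12k^{2-4\delta}|s|\ge\tfrac12k^{-1-3\delta}. \]
This follows from \eqref{eq.super} when $s>0$ and $r=s-|Y_s|$, and otherwise from $|r|\ge|s|$. So for $\kappa\le k^{1-\delta}$ the phase in $\Gamma(s,r)$ has a monotone derivative of modulus at least $|r|/2$. The region $\kappa\ge k^{1-\delta}$ contributes $O(k)$. Splitting the rest at $\kappa=1/|r|$ and integrating by parts once, we get
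\[ |\Gamma(s,r)|\ls(k|r|)^{-1/2}+k\ls k^{3\delta/2}. \]
These terms contribute $O(k^{3\delta/2}\log(1/k))=o(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.speed}]
Let $\mc R_k$ be the set of $t\ge0$ for which $Y_s=X_{t+s}-X_t$ satisfies \eqref{eq.super}. For small $k$, (W1) allows us to take $f=f_k$ in \eqref{eq.rad}. The part of $I_\infty f_k/\hat W$ at frequency $\lambda$ has $L^2$-norm $O(k^{-1/2}\lambda^{-5/2-m})$. Lemma \ref{lem.test} and \eqref{eq.strichartz}, summed over dyadic $\lambda\gtrsim k^{1+\delta}$, give
\begin{equation}\label{eq.Rk}
|\mc R_k|\ls\|\phi_{I_\infty f_k/\hat W}\|_{L^2_tL^\infty_x}^2\ls k^{-(4+2m)(1+\delta)} .
\end{equation}

Put $d(s,t)=|X_t-X_s|-(t-s)$. This quantity is subadditive under subdivision of $[s,t]$. Let $\alpha=(1+5\delta)/(3+\delta)$, so that $(3+\delta)(1-\alpha)=2-4\delta$, and let $A\ge12$ be a large constant. Call an interval \emph{tame} if $d(s,t)\le A(t-s)^\alpha$ for all its subintervals $[s,t]$. Call it \emph{critical} if it is tame, has positive length, and equality holds for the whole interval. Critical intervals have length at least $(A/L)^{1/(1-\alpha)}$, and all shorter intervals are tame.

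Let $[t',t'']$ be critical, with length $\tau\in[2\ell,4\ell]$. Define $k$ by $\ell=k^{-3-\delta}$. It is as small as we need if $A$ is large. Suppose that $0\le t-t'\le(2Ak)^{-1/\alpha}$, which is at most $\ell$, and that $0\le s\le\ell$. Subadditivity and concavity give
\begin{align*}
d(t,t+s)&\ge A\tau^\alpha-A(\tau-s)^\alpha-A(t-t')^\alpha\\
&\ge A\alpha\tau^{\alpha-1}s-\frac1{2k}\ge k^{2-4\delta}s-\frac1{2k}.
\end{align*}
Thus $|\mc R_k\cap[t',t'']|\gtrsim k^{-1/\alpha}$. We combine this with \eqref{eq.Rk} and sum over dyadic lengths. It follows that any family of non-overlapping critical intervals of length at most $\ell$ has at most $C\ell^{(1+2m)/3+O(\delta)}$ members.

Now divide $[s,t]$, starting from the left, into consecutive tame intervals, each as long as possible. There are finitely many of them, and by continuity each one except the last contains a critical interval. Treating separately those of length at most $\ell$ and those of length greater than $\ell$, we obtain, for every $\ell\ge1$,
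\[ d(s,t)\ls\ell^{\frac{1+2m}3+\alpha+O(\delta)}+(t-s)\ell^{\alpha-1}. \]
Since $\alpha=\frac13+O(\delta)$, the choice $\ell=\jb{t-s}^{3/(4+2m)}$, with $\delta$ small, completes the proof.
\end{proof}

\subsection{Asymptotics of the Field}

Let $K=\phi_{|\xi|^2|\hat W|^2}$. By Proposition \ref{prop.speed}, only very low frequencies can be stationary along long chords of the trajectory, and at those frequencies the symbol of $K$ is small. A localization of stationary points near the origin is also exploited in \cite{Le}.

\begin{lemma}\label{lem.K}
For $0\le s\le t$, we have $|K(t-s,X_t-X_s)|\ls\jb{t-s}^{-21/10}$.
\end{lemma}

\begin{proof}
We may assume that $\tau=t-s$ is large. Let $\lambda_0=\tau^{-1/(4+2m)+\varepsilon}$, with $\varepsilon$ small. Proposition \ref{prop.speed} gives $|X_t-X_s|\le\tau(1+\lambda_0^2/8)$. Since $\lambda_0^3\tau\ge\tau^{1/4}$, estimate \eqref{eq.front} shows that the dyadic pieces with $\lambda\ge\lambda_0$ contribute $O(\tau^{-3})$. By (W1) and Taylor's theorem, a piece with $\lambda\le\lambda_0$ is $\lambda^{2+2m}$ times a bump. By \eqref{eq.disp}, these pieces contribute $O(\lambda_0^{5/2+2m}\tau^{-3/2})$. It remains to note that
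\[ \frac32+\frac{5/2+2m}{4+2m}\ge\frac{17}8>\frac{21}{10}.\qedhere \]
\end{proof}

Define
\[ \hat B_+=\hat B_0-iI_\infty,\qquad c_t=b_t-\Theta_t\hat B_+=i\Theta_t(I_\infty-I_t). \]

\begin{lemma}\label{lem.strong}
If $t_j\to\infty$ and $v_{t_j}\to p$, then $|p|\le1$ and $c_{t_j}\to g_p$ in the norm of $\mc K$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop.relax}, $X_{t_j+s}-X_{t_j}\to ps$ for each $s\in\R$. Proposition \ref{prop.speed} then forces $|p|\le1$. For $\psi\in C_c^\infty(\R^3\setminus\{0\})$, estimate \eqref{eq.schwartz} and dominated convergence give
\begin{align*}
\int c_{t_j}\psi\,d\xi&=i\int_0^\infty\phi_{\hat W\psi}(s,X_{t_j+s}-X_{t_j})\,ds\\
&\longrightarrow i\int_0^\infty\phi_{\hat W\psi}(s,ps)\,ds=\int g_p\psi\,d\xi .
\end{align*}
In the last step we used that $h_p>0$ on the support of $\psi$. Hence $c_{t_j}\to g_p$ weakly.

It remains to prove convergence of the norms. Since $I_\infty-I_t\to0$ weakly,
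\begin{align*}
\|c_t\|_{\mc K}^2&=-\langle I_\infty-I_t,I_t\rangle_{\mc K}+o(1)\\
&=-\int_0^\infty\!\!\int_0^tK(s+s',X_{t+s}-X_{t-s'})\,ds'\,ds+o(1).
\end{align*}
By Lemma \ref{lem.K}, the integrand is dominated by $C\jb{s+s'}^{-21/10}$, which is integrable on the quadrant. Therefore
\begin{align*}
\lim_j\|c_{t_j}\|_{\mc K}^2&=-\int_0^\infty\!\!\int_0^\infty K(s+s',p(s+s'))\,ds'\,ds\\
&=-\lim_{\eta\searrow0}\int\frac{|\xi|^2|\hat W|^2}{(\eta-ih_p)^2}\,d\xi=\|g_p\|_{\mc K}^2 .
\end{align*}
Here we inserted the factor $e^{-\eta(s+s')}$, and then used $g_p\in\mc K$ to pass to the limit.
\end{proof}

\subsection{Completion of the Proof of Theorem \ref{thm.main}}

Let $p$ and $p'$ be limit points of $v_t$. We evaluate the constant $\Lambda_p$ of \eqref{eq.Lambda} along a sequence with $v_{t_j}\to p'$, writing $b_t=c_t+\Theta_t\hat B_+$. By \eqref{eq.RL}, $\Theta_t\hat B_+\to0$ weakly in $\mc K$. Together with Lemma \ref{lem.strong}, this gives
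\[ \Lambda_p=|p'-p|^2+\int uh_p|g_{p'}-g_p|^2d\xi+\int uh_p|\hat B_+|^2d\xi . \]
The same formula holds with $p$ in place of $p'$. Hence $p'=p$, and $v_t$ has a limit $v_\infty$.

By Lemma \ref{lem.strong}, $|v_\infty|\le1$ and $c_t\to g_{v_\infty}$. Equivalently,
\[ \|\hat B_t-e^{-i\xi\cdot X_t}g_{v_\infty}-e^{-ith}\hat B_+\|_{\mc K}\to0 . \]
Returning to the variable $\beta$ gives \eqref{eq.main}. \qed

\section{Proofs of Theorem \ref{thm.rates} and Proposition \ref{prop.circle}}\label{sec.ratespf}

\subsection{Proof of Theorem \ref{thm.rates}}

We use the memory equation of \cite[Section 5]{EFGSS}, started at a late time. The convergence of $v_t$ takes the place of the smallness assumed there.

Let $\mc P$ be the class of functions $f$ for which $\rho f(\rho\theta)$ is smooth on $[0,\infty)\times\mathbb S^2$ and rapidly decreasing with all its derivatives. It contains $\hat B_0$, and hence every $b_t$ by \eqref{eq.duhamel}. For $|p|<1$ it contains $g_p$ and its $p$-derivatives. For $f\in\mc P$ and $p$ in a compact subset of the open unit ball,
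\begin{equation}\label{eq.t4}
\Big|\nabla_p^j\int e^{-i\tau h_p}\,\xi u\overline{\hat W}f\,d\xi\Big|\ls\jb\tau^{-4},\qquad j=0,1 .
\end{equation}
Indeed, in polar coordinates the amplitude is $\tau^j\rho^{3+j}$ times a smooth function, and $\partial_\rho h_p\simeq\jb\rho$. So we can integrate by parts $4+j$ times.

Given a small $\eta>0$, choose $T$ with $|v_t-v_\infty|\le\eta$ for $t\ge T$. Let $\bar v(s,t)=(X_t-X_s)/(t-s)$. By \eqref{eq.b}, the difference $d_t=b_t-g_{v_t}$ satisfies
\begin{equation}\label{eq.d}
d_t=e^{-i(t-T)h_{\bar v(T,t)}}d_T+\int_T^te^{-i(t-s)h_{\bar v(s,t)}}\frac{\hat W\,\xi\cdot\dot v_s}{h_{v_s}^2}\,ds,
\end{equation}
and $\dot v_t=\int\xi u\Im(\overline{\hat W}d_t)\,d\xi$. With \eqref{eq.t4}, this yields
\begin{equation}\label{eq.memory}
\Big|\dot v_t+\int_T^tM(t-s)\dot v_s\,ds\Big|\le\frac{C_T}{\jb{t-T}^4}+C\eta\int_T^t\frac{|\dot v_s|}{\jb{t-s}^4}\,ds,
\end{equation}
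where $C$ does not depend on $\eta$ or $T$, and
\[ M(\tau)=\int\xi\otimes\xi\;u|\hat W|^2\,\frac{\sin(\tau h_{v_\infty})}{h_{v_\infty}^2}\,d\xi=O(\jb\tau^{-4}). \]

For $\Re z>0$, the Laplace transform of $M$ is
\[ \tilde M(z)=\int_0^\infty\frac{S(\omega)}{\omega^2+z^2}\,d\omega,\qquad S(\omega)=\frac1\omega\int_{h_{v_\infty}=\omega}\frac{\xi\otimes\xi\;u|\hat W|^2}{|\nabla h_{v_\infty}|}\,d\Sigma . \]
The real matrices $S(\omega)$ are positive definite. Thus $\tilde M(z)$ is positive definite for real $z\ge0$. At every other point of the closed right half-plane its imaginary part is definite. On the imaginary axis, that imaginary part equals $\pm\pi S(|z|)/(2|z|)$. Hence $1+\tilde M(z)$ is invertible for $\Re z\ge0$.

For an integrable kernel $M$ with this property, the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS} provides $N\in L^1(0,\infty)$ such that $\delta_0+N$ is the convolution inverse of $\delta_0+M$. Then $N=-M-M*N$ is bounded, and
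\[ \tau N=-(\delta_0+N)*(\tau M)*(\delta_0+N). \]
For $0\le a\le3$, this identity improves a bound $|N|\ls\jb\tau^{-a}$ to $|N|\ls\jb\tau^{-a-1}$. So $|N|\ls\jb\tau^{-4}$.

We apply $\delta_0+N$ to the expression on the left of \eqref{eq.memory}. The finite quantity $\mc M(t)=\sup_{T\le s\le t}\jb{s-T}^4|\dot v_s|$ then satisfies $\mc M(t)\le C_T'+C'\eta\mc M(t)$. For small $\eta$ we conclude that $|\dot v_t|\ls\jb t^{-4}$. The bounds on $v_t$ and $X_t$ follow by integration.

Finally, summing \eqref{eq.disp} over dyadic frequencies shows that, for $f\in\mc P$,
\[ \|\phi_f(\tau)\|_{L^\infty}\ls\jb\tau^{-4/3},\qquad\|\phi_{uf}(\tau)\|_{L^\infty}\ls\jb\tau^{-3/2}. \]
Inserted in \eqref{eq.d}, these give the stated rates for the imaginary and real parts of $\beta_t-\gamma_{v_t}(\cdot-X_t)$. Replacing $(v_t,X_t)$ by $(v_\infty,\bar X+v_\infty t)$ changes $e^{-i\xi\cdot X_t}g_{v_t}$ by $O(t^{-2})$ in $L^1$, which is acceptable. \qed

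\subsection{Proof of Proposition \ref{prop.circle}}

Let $\hat W$ be smooth, real, radial and supported in $\{h\le1/2\}$, with $\hat W(0)\ne0$. Prescribe $X_t=r(\cos t,\sin t,0)$. For $0<h(\xi)\le1/2$, the first equation in \eqref{eq.b} has the Floquet multiplier $e^{-2\pi ih}\ne1$. It therefore has a unique $2\pi$-periodic solution $b_t(\xi)$, which we extend by zero to the other $\xi$. This solution is smooth in $r$, and it and its $r$-derivatives are $O(|\hat W|/h)$. In particular $b_t\in\mc K$.

By uniqueness, $b_t$ is even in $\xi_3$ and rotates rigidly with the particle. So the force $F_t=\int\xi u\hat W\Im b_t\,d\xi$ is horizontal and rotates with the particle. The quantity $\frac12\|b_t\|_{\mc K}^2+\Re\int u\hat Wb_t\,d\xi$ is constant, and its derivative equals $-v_t\cdot F_t$. Hence $F_t=c(r)\ddot X_t$ for some real $c(r)$.

Expanding in $r$, we find
\[ b_t=-\frac{\hat W}h+\frac{\hat W\,\xi\cdot(hv_t+i\dot v_t)}{h(1-h^2)}+O\Big(r^2\frac{|\hat W|}h\Big), \]
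and therefore
\[ \lim_{r\to0}c(r)=\int\frac{\xi_1^2\,u\hat W^2}{h(1-h^2)}\,d\xi>0 . \]
Fix a small $r$, and multiply $W$ and $b$ by $c(r)^{-1/2}$. Then $F_t=\ddot X_t$, so both equations in \eqref{eq.b} hold. \qed

\appendix

\section{Decay Estimates}\label{sec.decay}

The estimates below are standard; compare \cite{GNT} and \cite[Appendix B]{EFGSS}. A \emph{bump at frequency $\lambda$} is a function $\psi(\xi/\lambda)$, where $\psi$ is supported in $1/2\le|\xi|\le2$ and ranges over a bounded subset of $C^\infty$.

\begin{lemma}
Let $f$ be a bump at frequency $\lambda$, and let $\lambda_*=\min(\lambda,1)$. Then, for every $N$,
\begin{alignat}{2}
\label{eq.disp}|\phi_f(t,x)|&\ls\lambda^3\jb{\lambda_*t}^{-1}\jb{\lambda_*^3t}^{-1/2}&\qquad&\text{for all }t,x,\\
\label{eq.inside}|\phi_f(t,x)|&\ls_N\lambda^3\jb{\lambda t}^{-N}&&\text{if }|x|\le|t|/2,\\
\label{eq.front}|\phi_f(t,x)|&\ls_N\lambda^3\jb{\lambda_*^3t}^{-N}&&\text{if }|x|\le(1+\lambda_*^2/8)|t| .
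\end{alignat}
\end{lemma}

\begin{proof}
Regard $h$ as a function of $\rho=|\xi|$. Then $h'(\rho)\ge1+\min(\rho,1)^2$ and $h''(\rho)\simeq\min(\rho,1)$. In the region of \eqref{eq.inside}, the radial derivative of the phase has modulus $\gtrsim|t|\jb\lambda$. In the region of \eqref{eq.front}, it has modulus $\gtrsim|t|\lambda\lambda_*$. For $j\ge1$, its $j$-th derivative is $O(|t|\lambda_*\lambda^{1-j})$. Repeated integration by parts in $\rho$ proves these two estimates.

For \eqref{eq.disp} we may assume $|x|\ge|t|/2$. We may also take $f$ radial, supported in a slightly larger annulus, since the general case follows by convolution with a kernel bounded in $L^1$. Then
\[ \phi_f(t,x)=\frac{4\pi}{|x|}\int_0^\infty e^{ith(\rho)}\sin(\rho|x|)f(\rho)\rho\,d\rho . \]
The trivial estimate and van der Corput's lemma bound this by $C|t|^{-1}\lambda\min(\lambda,|\lambda_*t|^{-1/2})$. Together with $|\phi_f|\ls\lambda^3$, this gives \eqref{eq.disp}.
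\end{proof}

Summing \eqref{eq.disp} over dyadic $\lambda$, we find a Schwartz seminorm $\|\cdot\|_*$ such that
\begin{equation}\label{eq.schwartz}
|\phi_f(t,x)|\le\|f\|_*\jb t^{-3/2},\qquad f\in\mc S .
\end{equation}
By density,
\begin{equation}\label{eq.RL}
\lim_{|t|\to\infty}\|\phi_f(t)\|_{L^\infty}=0,\qquad f\in L^1 .
\end{equation}
For a bump $f$ at frequency $\lambda\le1$, integrating \eqref{eq.disp} in time gives
\begin{equation}\label{eq.L1}
\|\phi_f\|_{L^1_tL^\infty_x}\ls\lambda^2\log(2/\lambda).
\end{equation}
By Young's inequality, convolution with $\phi_f$ maps $L^2_tL^1_x$ to $L^2_tL^\infty_x$ with the same bound. The $TT^*$ argument then shows that, for $g\in L^2$ supported in $\lambda/2\le|\xi|\le2\lambda$ with $\lambda\le1$,
\begin{equation}\label{eq.strichartz}
\|\phi_g\|_{L^2_tL^\infty_x}\ls\lambda\sqrt{\log(2/\lambda)}\,\|g\|_{L^2}.
\end{equation}

\end{document}
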